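\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\MT}{\mathsf{MT}}
\newcommand{\MCov}{\operatorname{MCov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}

\title{Bass martingales between random measures and the critical dimension of martingale matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
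\maketitle

\begin{abstract}
The Ajtai--Koml\'os--Tusn\'ady theorem and the transport from Lebesgue measure to the Poisson process identify two as the critical dimension of optimal transport between random measures.

We prove martingale counterparts of these results, for which the critical dimension is four. Between ergodic stationary random measures, the martingale Benamou--Brenier problem is solved by a Bass martingale whenever its value is finite. No irreducibility assumption is needed. A stationary Bass martingale from Lebesgue measure to the Poisson process exists if and only if $d\ge5$. On the four-dimensional torus, the least variance of a martingale from a density $p$ to an $n$-sample of $p$ is asymptotic to
\[
\frac1\pi\sqrt{\frac23}\,\Big(\int p^{2/3}\Big)^{3/4}\sqrt{\frac{\log n}{n}}.
\]
A similar formula gives the exact amount by which sampling violates the convex order in $\R^4$.
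\end{abstract}

\section{Introduction}

Backhoff-Veraguas, Beiglb\"ock, Schachermayer and Tschiderer \cite{BBST} proved a Brenier theorem for martingales. An irreducible pair of square-integrable probabilities in convex order is joined by a Bass martingale, that is, a monotone image of Brownian motion. This martingale solves the martingale Benamou--Brenier problem of \cite{BBHK}.

In applications the marginals are often random samples, and sampling does not preserve the convex order \cite{ACJ,GO}. This raises two questions. When can random measures be joined by a Bass martingale, and how much variance does this take? We answer both, after recalling the classical picture.

\subsection{Random matching in classical optimal transport}

Let $\lambda$ be Lebesgue measure and let $\mu_n$ be the empirical measure of $n$ independent uniform points of $\T^d=\R^d/\Z^d$. The quadratic cost $\E\,\mathcal W_2^2(\lambda,\mu_n)$ has order $n^{-1}$ for $d=1$ and $n^{-2/d}$ for $d\ge3$. For $d=2$ all scales contribute and a logarithm appears \cite{AKT}. The exact asymptotics $\log n/(4\pi n)$ were predicted in \cite{CLPS} and proved by Ambrosio, Stra and Trevisan \cite{AST}. In infinite volume, Lebesgue measure can be transported to the Poisson process at finite quadratic cost per unit volume precisely when $d\ge3$. The optimal transport is then the gradient of a convex function \cite{HP,HS}.

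\subsection{Martingale optimization problem}

Let $(\tau_z)_{z\in\R^d}$ be a measurable, measure-preserving and ergodic flow on a standard probability space $(\Omega,\PP)$. Let $\xi,\eta$ be stationary random measures on $\R^d$ of intensity one. Thus $\xi^{\tau_z\omega}=\xi^\omega(\,\cdot+z)$ and $\E\,\xi([0,1)^d)=1$, and likewise for $\eta$.

A probability kernel $\kappa$ from $\Omega$ to $\R^d$ defines random probabilities $\pi_x$, the translates of $\kappa(\tau_x\omega)$ by $x$. We call $\pi$ a \emph{stationary martingale transport}, and write $\pi\in\MT(\xi,\eta)$, if almost surely $\int\pi_x\,\xi(dx)=\eta$ and $\pi_x$ has barycenter $x$ for $\xi$-a.e.\ $x$, and if
\[
V(\pi):=\E\int_{[0,1)^d}\int|y-x|^2\,\pi_x(dy)\,\xi(dx)<\infty .
\]
We identify transports that agree almost surely for $\xi$-a.e.\ $x$, and we set $V(\xi,\eta):=\inf_\pi V(\pi)$. In contrast to the case of probabilities on $\R^d$, the variance is not determined by the marginals.

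Let $\gamma_x^T$ be the Gaussian law with mean $x$ and covariance $TI$. Among martingales $dM=\sigma\,dB$ with $M_0=x$ and $M_1\sim\pi_x$, the least value of $\E\int_0^1|\sigma_t-\sqrt T I|^2dt$ is $\mathcal W_2^2(\pi_x,\gamma_x^T)$, see \cite{BBHK}. The martingale Benamou--Brenier problem with reference variance $T>0$ therefore reads
\begin{equation}\tag{MBB}\label{MBB}
\inf_{\pi\in\MT(\xi,\eta)}\ \E\int_{[0,1)^d}\mathcal W_2^2(\pi_x,\gamma_x^T)\,\xi(dx).
\end{equation}

\subsection{Stationary Bass martingales}

\begin{definition}
A transport $\pi\in\MT(\xi,\eta)$ is a \emph{stationary Bass martingale} if, almost surely, there are a convex $v\colon\R^d\to\R$ and a Borel map $\zeta$ such that $\pi_x=\nabla v(\gamma^1_{\zeta(x)})$ for $\xi$-a.e.\ $x$.
\end{definition}

The particle that starts at $x$ then follows $M_t=(\nabla v*\gamma^{1-t})(\zeta(x)+B_t)$. A single convex function serves for all particles.

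\begin{theorem}\label{thm:bass}
Suppose that $\MT(\xi,\eta)\neq\varnothing$. For every $T>0$, problem \eqref{MBB} has a unique optimizer, and it is a stationary Bass martingale. Its variance tends to $V(\xi,\eta)$ as $T\downarrow0$.
\end{theorem}

For probabilities on $\R^d$, irreducibility is necessary for the existence of a Bass martingale \cite{BBST}. Here it turns out to hold automatically. What can fail is the finiteness of the variance.

\begin{theorem}\label{thm:poisson}
Let $\Pi,\Pi'$ be independent Poisson processes of intensity one on $\R^d$, and let $(\xi,\eta)$ be $(\lambda,\Pi)$, $(\Pi,\lambda)$ or $(\Pi,\Pi')$. The following are equivalent:
\begin{enumerate}
\item[(1)] $d\ge5$.
\item[(2)] $\MT(\xi,\eta)\neq\varnothing$.
\item[(3)] There is a stationary Bass martingale from $\xi$ to $\eta$.
\end{enumerate}
\end{theorem}

\subsection{Martingale matching of random samples}

Probabilities $\mu,\nu$ on $\T^d$ correspond to the special case $\Omega=\T^d$. Then
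\[
V(\mu,\nu)=\inf\big\{\E|Y-X|^2:\ \E[Y|X]=X,\ X\sim\mu,\ Y\sim\nu \text{ modulo }\Z^d\big\},
\]
where $X,Y$ take values in $\R^d$. This value is always finite. By Theorem \ref{thm:bass}, it is also the infimum of the variances of Bass martingales from $\mu$ to $\nu$. We call a density \emph{regular} if it is bounded and almost everywhere continuous. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\mu$ be a probability on $\T^d$ with regular density $p$, and let $\mu_n$ be the empirical measure of $n$ independent points of law $\mu$. Then $\E V(\mu,\mu_n)\asymp n^{-1/2}$ for $d\le3$ and $\E V(\mu,\mu_n)\asymp n^{-2/d}$ for $d\ge5$. For $d=4$,
\begin{equation}\label{eq:main}
\sqrt{\frac n{\log n}}\;V(\mu,\mu_n)\longrightarrow\frac1\pi\sqrt{\frac23}\,\Big(\int p^{2/3}\Big)^{3/4}\qquad\text{in }L^2 .
\end{equation}
The same holds for $V(\mu_n,\mu)$. It also holds for two independent empirical measures, with the limit multiplied by $\sqrt2$.
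\end{theorem}

For probabilities on $\R^d$, the failure of the convex order is measured by the barycentric cost
\begin{equation}\label{eq:bary}
\mathcal B(\mu,\nu):=\inf_{X\sim\mu,\,Y\sim\nu}\E\big|\E[Y|X]-X\big|=\sup\Big\{\int\psi\,d(\mu-\nu):\ \psi\text{ convex and $1$-Lipschitz}\Big\}.
\end{equation}
The equality is proved in \cite{GRST}. This cost is the least relaxation of the martingale constraint, in the sense of \cite{GO}, that makes the transport problem feasible.

\begin{theorem}\label{thm:euclid}
Let $\mu$ be a probability on $\R^4$ with a regular, compactly supported density $p$. Then
\[
\sqrt{\frac n{\log n}}\;\mathcal B(\mu,\mu_n)\longrightarrow(72\pi^2)^{-1/4}\Big(\int p^{2/3}\Big)^{3/4}\qquad\text{in }L^2,
\]
and the same holds for $\mathcal B(\mu_n,\mu)$.
\end{theorem}

We do not obtain limiting constants for $d\ge5$. Theorem \ref{thm:poisson} makes no assertion about transports of infinite variance.

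\subsection{Dual viewpoint}

The dual problem asks for a convex function that is as strongly correlated with the sampling noise as possible. In classical planar matching one may linearize the Monge--Amp\`ere equation \cite{CLPS,AST}. Here the Hessian $A$ of a near-optimal function changes by order one as we pass through the scales, so the problem stays nonlinear.

It can be solved because white noise and convexity are both invariant under volume-preserving linear maps. At a given scale, a perturbation of $A$ of relative size $\eps$ gains a multiple of $\eps(\det A)^{1/4}$. By concavity, it also lowers the mean of $(\det A)^{1/4}$ by a multiple of $\eps^2(\det A)^{1/4}$. The same functional thus measures the gain and pays for it, and only a scalar optimization remains. The main work is to prove that no convex function does better. This includes functions whose Hessian concentrates near hypersurfaces, where there is no perturbative description.

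\subsection{Literature}

Invariant transports of stationary random measures are studied in \cite{HP,LT}, and optimal ones in \cite{HS}. We are not aware of earlier work that imposes a martingale constraint on them. Our passage from global to local optimality is modelled on \cite{HS}. The local Bass structure comes from \cite{BBST}.

The effect of sampling on the convex order is studied in \cite{ACJ,GO,KKRW}. Bronshtein's entropy estimate \cite{Br} and chaining give the known bound \eqref{eq:entropy} for empirical processes indexed by convex functions, see e.g.\ \cite{CRLVP}. It yields the upper bounds in Theorem \ref{thm:main} for $d\ne4$, but only $n^{-1/2}\log n$ for $d=4$. The idea of building a test function scale by scale goes back to \cite{AKT}, and heat regularization is the basic tool of \cite{AST}.

\subsection{Structure of the paper}

Section \ref{sec:not} fixes notation. Section \ref{sec:dual} contains the duality and the first part of Theorem \ref{thm:main}. Theorems \ref{thm:bass} and \ref{thm:poisson} are proved in Sections \ref{sec:bass} and \ref{sec:poisson}. Section \ref{sec:prep} states three propositions on white noise in dimension four. The upper and lower bounds are proved in Sections \ref{sec:upper} and \ref{sec:lower}, and Section \ref{sec:end} completes the proofs of Theorems \ref{thm:main} and \ref{thm:euclid}. A concentration lemma and the Gaussian approximation are proved in the appendices.

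\section{Definitions and notation}\label{sec:not}

\begin{itemize}
\item We write $\gamma^t=\gamma_0^t$ and $\gamma=\gamma^1$, also for their densities. Matrices and tensors carry the Euclidean norm. $\MCov(q,\gamma)$ is the maximum of $\E\langle Y,G\rangle$ over couplings of $Y\sim q$ and $G\sim\gamma$.
\item The Palm probability $\PP_\xi$ is defined by Campbell's formula $\E\int F(\tau_x\omega,x)\,\xi(dx)=\int\E_\xi F(\omega,x)\,dx$. We use the mass transport principle, see \cite{LT}: the marginals of a stationary random measure on a product of copies of $\R^d$ have equal intensities.
\item $\cS$ is the set of periodic functions $u$ of mean zero such that $u+|x|^2$ is convex. They satisfy $|\partial_iu|\le1$, and $2I+\nabla^2u$ is a positive semidefinite measure of mass $2I$ on $\T^d$. We write $u_t=u*\gamma^t$.
\item If $u$ is smooth and periodic, $a\in\R$ and $A=aI+\nabla^2u$, then integration by parts gives
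\begin{equation}\label{eq:null}
\int_{\T^d}\det A=a^d,\qquad\int_{\T^d}\big((\tr A)^2-|A|^2\big)=d(d-1)a^2 .
\end{equation}
\item Uniformly bounded and uniformly Lipschitz convex functions on a cube in $\R^d$ have $\eps$-entropy $O(\eps^{-d/2})$ in the supremum norm \cite{Br}. For a bounded class $\mathcal F$ with this entropy and any i.i.d.\ points, Dudley's truncated entropy integral gives
\begin{equation}\label{eq:entropy}
\E\sup_{f\in\mathcal F}\Big|\frac1n\sum_{i\le n}\big(f(X_i)-\E f(X_i)\big)\Big|\le C\begin{cases}n^{-1/2},&d\le3,\\ n^{-1/2}\log(2+n),&d=4,\\ n^{-2/d},&d\ge5.\end{cases}
\end{equation}
\item We use standard concentration inequalities \cite{BLM}. In particular, consider a centered stationary Gaussian trigonometric polynomial with variance $\sigma^2$ and frequencies of size at most $K$. Its maximal modulus on a cube of side $h$ has mean at most $C\sigma\sqrt{\log(2+Kh)}$, and sub-Gaussian deviations of size $\sigma$.
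\end{itemize}

\section{Duality for martingale matching}\label{sec:dual}

\begin{lemma}\label{lem:dual}
For probabilities $\mu,\nu$ on $\T^d$ we have $V(\mu,\nu)=\sup_{u\in\cS}\int u\,d(\mu-\nu)$.
\end{lemma}

\begin{proof}
The inequality ``$\ge$'' is Jensen's inequality for $u+|x|^2$. Conversely, $\nu\mapsto V(\mu,\nu)$ is convex. It is weakly lower semicontinuous, since the martingale property passes to limits in law under a bound on second moments. The Fenchel--Moreau theorem and measurable selection give
\[
V(\mu,\nu)=\sup_{f\in C(\T^d)}\Big(\int Qf\,d\mu-\int f\,d\nu\Big),\qquad Qf(x):=\inf_{\E U=0}\E\big[f(x+U)+|U|^2\big].
\]
The function $Qf$ is periodic, $Qf\le f$, and $Qf+|x|^2$ is the convex hull of $f+|x|^2$. We may therefore replace $f$ by $Qf$, which lies in $\cS$ up to a constant.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{thm:main}]
The upper bounds for $d\neq4$ follow from Lemma \ref{lem:dual} and \eqref{eq:entropy}. For $d\le3$, the lower bound follows from the central limit theorem for $u=\pm c\cos2\pi x_1$. For $d\ge5$, note that $p$ is bounded. Hence, with probability at least $1/2$, a point of law $\mu$ is at distance at least $cn^{-1/d}$ from any given $n$ points.
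\end{proof}

\section{Irreducibility and existence of stationary Bass martingales}\label{sec:bass}

We use the following special case of \cite[Definition 7.2, Theorems 6.6 and 7.6]{BBST}.

\begin{theorem}[\cite{BBST}]\label{thm:BBST}
Let $\mu,\nu$ be probabilities on $\R^d$ with finite second moments. Suppose that they have a martingale coupling whose kernels $\mu$-a.e.\ charge every open half-space. Then the martingale coupling that maximizes $\int\MCov(\pi_x,\gamma)\,\mu(dx)$ has the form $\pi_x=\nabla v(\gamma^1_{\zeta(x)})$ for a convex $v\colon\R^d\to\R$.
\end{theorem}

To verify the hypothesis, we show that every stationary random measure is preserved by a martingale kernel that spreads mass everywhere. The first step is a smooth version of the Voronoi conductances of \cite{CFL}. The second is Kac's return time construction.

\begin{lemma}\label{lem:spread}
There is $\pi\in\MT(\eta,\eta)$ with $V(\pi)\le2d$ such that, almost surely, $\eta\ll\pi_y$ for $\eta$-a.e.\ $y$.
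\end{lemma}

\begin{proof}
\emph{Step 1.} Put
\[
Z(z)=\int e^{-|z-y|^2/2}\,\eta(dy),\qquad k(z,y)=\frac{e^{-|z-y|^2/2}}{Z(z)},\qquad K_z(dy)=k(z,y)\,\eta(dy).
\]
The probability $K_z$ has mean $m(z)=z+\nabla\log Z(z)$ and covariance $I+\nabla^2\log Z(z)$. For $\eps>0$, the stationary field $f_\eps=\log(Z+\eps)$ has integrable gradient and Laplacian, so $\E\Delta f_\eps(0)=0$. Moreover $f_\eps+|z|^2/2$ is convex, so $\Delta f_\eps\ge-d$. Fatou's lemma gives $\E\tr\operatorname{Cov}K_0\le d$.

Let $J=\int K_z\otimes K_z\,dz$. Both marginals of $J$ equal $w\eta$, where $w(y)=\int k(z,y)\,dz$. By mass transport, $w\eta$ has intensity one and $|y-y'|^2J$ has intensity at most $2d$. Since $\nabla_zk=(y-m)k$, we get $k(\cdot,y)\in W^{1,1}(\R^d)$ for $\eta$-a.e.\ $y$. Hence
\[
\int k(z,y)\,(m(z)-y)\,dz=-\int\nabla_zk(z,y)\,dz=0,
\]
which says that $J$ is a martingale coupling.

\emph{Step 2.} Add to $J$ the identity coupling of $\eta$. This gives a martingale kernel $P$ that preserves $(1+w)\eta$. Start the chain $P$ from $\eta$. After each step, stop it with probability $1/(1+w)$, evaluated at the current position. The mass still running after $j$ steps is given by $\eta_0=\eta$ and $\eta_{j+1}=\frac w{1+w}(\eta_jP)$. By induction, $\sum_j\eta_j\le(1+w)\eta$.

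It follows that the intensity of $\eta_j$ tends to zero, and that the total variance of all steps is at most $2d$. The stopped mass $\frac1{1+w}\sum_j\eta_jP$ is at most $\eta$ and has intensity one, so it equals $\eta$. By optional stopping we obtain an element of $\MT(\eta,\eta)$. The mass stopped after the first step already dominates a measure equivalent to $\eta$.
\end{proof}

\begin{lemma}\label{lem:slope}
Let $q,q'$ be probabilities with finite second moments, and put
\[
D_\eps=\eps^{-1}\big[\MCov((1-\eps)q+\eps q',\gamma)-(1-\eps)\MCov(q,\gamma)\big].
\]
Then $D_\eps\ge0$. If $q'$ charges an open half-space that is $q$-null, then $D_\eps\to\infty$ as $\eps\downarrow0$.
\end{lemma}

\begin{proof}
Mix an optimal coupling of $(q,\gamma)$ with $q'\otimes\gamma$, with weights $1-\eps$ and $\eps$. This shows $D_\eps\ge0$.

For the second claim, rotate so that $y_1\le b$ holds $q$-a.s.\ and $h:=q'(y_1\ge b+c)>0$, where $c>0$. Define $t_\eps\to\infty$ by $(1-\eps)\gamma(z_1>t_\eps)=\eps h$. Remove the part $\{z_1>t_\eps\}$ of the first coupling and the part $\{y_1\ge b+c\}$ of the second. Both have mass $\eps h$. Draw $(Y,G)$ and $(Y',G')$ independently from these two parts, and exchange the first coordinates of $G$ and $G'$. In each of $G$ and $G'$ the first coordinate is independent of the others, so the marginals of the mixture are preserved. The covariance increases by $\eps h\,\E[(G_1-G_1')(Y_1'-Y_1)]$. Since $G'$ is centered and independent of $(Y,Y')$, this is at least $\eps hc\,t_\eps$.
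\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bass}]
\emph{Step 1: existence and uniqueness.} Problem \eqref{MBB} amounts to minimizing $\E|U-G|^2$ over laws of triples $(\omega,U,G)$ with the following properties: $(\omega,G)\sim\PP_\xi\otimes\gamma^T$, $\E[U|\omega]=0$, and
\[
\E\int H(\tau_{-x}\omega)f(x+U)\,dx=\int H\,\eta(f)\,d\PP
\]
for bounded measurable $H$ and $f\in C_c(\R^d)$. Along a minimizing sequence, $U$ is bounded in $L^2$. A subsequence converges stably, that is, against bounded functions that are measurable in $\omega$ and continuous in $(U,G)$. The constraints pass to the limit, so a minimizer exists.

For any minimizer, Brenier's theorem shows that $U$ is a function of $(\omega,G)$. Applying this to the average of two minimizers gives uniqueness. Call the optimizer $\pi$ and its kernel $\kappa$. The triangle inequality gives $V(\pi)^{1/2}\le V(\xi,\eta)^{1/2}+2\sqrt{dT}$.

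\emph{Step 2: irreducibility.} Let $\pi'$, with kernel $\kappa'$, be $\pi$ followed by the transport of Lemma \ref{lem:spread}. By the ergodic theorem, $\eta$ almost surely charges every open half-space. Hence so does $\kappa'$, $\PP_\xi$-a.s. Compare $\kappa$ with $(1-\eps)\kappa+\eps\kappa'$. Since
\[
\mathcal W_2^2(q,\gamma^T)=\int|y|^2dq+dT-2\sqrt T\MCov(q,\gamma),
\]
optimality implies that $\E_\xi D_\eps$ stays bounded for $(q,q')=(\kappa,\kappa')$. By Lemma \ref{lem:slope} and Fatou's lemma, $\kappa$ charges every open half-space, $\PP_\xi$-a.s.

\emph{Step 3: local optimality.} Let $Q=[-R,R]^d$ with $R\in\mathbb N$. Let $\pi^Q$ minimize $\int_Q\mathcal W_2^2(\pi^Q_x,\gamma^T_x)\,\xi(dx)$ among martingale couplings of the finite measures $\xi|_Q$ and $\int_Q\pi_x\,\xi(dx)$. This is the problem of Theorem \ref{thm:BBST}. Its minimizer exists and is unique \cite{BBHK}, so it can be chosen measurably in $\omega$. Define $\pi^{Q+z}$ from $\pi^Q$ through the flow, and put
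\[
\tilde\pi_x=\frac1{\lambda(Q)}\int_{\{z:\,x\in Q+z\}}\pi_x^{Q+z}\,dz .
\]
By Fubini's theorem, $\tilde\pi\in\MT(\xi,\eta)$. By convexity and Campbell's formula, its cost is at most
\[
\frac1{\lambda(Q)}\,\E\int_Q\mathcal W_2^2(\pi_x^Q,\gamma_x^T)\,\xi(dx)\le\frac1{\lambda(Q)}\,\E\int_Q\mathcal W_2^2(\pi_x,\gamma_x^T)\,\xi(dx).
\]
The right side is the optimal value. So equality holds, and almost surely $\pi^Q_x=\pi_x$ for $\xi$-a.e.\ $x\in Q$.

\emph{Step 4: one convex function.} By Steps 2 and 3 and Theorem \ref{thm:BBST}, for every large $R$ we have $\pi_x=\nabla v_R(\gamma^1_{\zeta_R(x)})$ for $\xi$-a.e.\ $x\in[-R,R]^d$. For $R<R'$, choose an $x$ at which both representations hold. Uniqueness of the Brenier map from $\gamma$ to $\pi_x$ gives $\nabla v_R(\zeta_R(x)+\cdot)=\nabla v_{R'}(\zeta_{R'}(x)+\cdot)$ a.e. After adding constants to the maps $\zeta_R$, one function $v$ therefore serves for all $R$.
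\end{proof}

\section{Proof of Theorem \ref{thm:poisson}}\label{sec:poisson}

The equivalence of (2) and (3) follows from Theorem \ref{thm:bass}.

\smallskip
``(1) $\Rightarrow$ (2)'': Let $\Pi_n$ be the periodic extension of $n$ independent uniform points in a cube of volume $n$. Write $\tau_z$ also for the shift of configurations. We rescale the first part of Theorem \ref{thm:main}. It provides $(X_n,U_n)$ with $\E[U_n|\Pi_n,X_n]=0$ and $\E|U_n|^2\le C$. Given $\Pi_n$, the point $X_n$ is uniform in the cube, and $X_n+U_n$ is uniform among the $n$ points modulo periods.

Then $\tau_{X_n}\Pi_n$ converges in law to a Poisson process $\Pi$, and $\tau_{X_n+U_n}\Pi_n$ converges in law to $\Pi+\delta_0$. Let $(\Pi,U)$ be a subsequential limit of $(\tau_{X_n}\Pi_n,U_n)$. Shifts are continuous and $(U_n)$ is uniformly integrable, so
\[
\tau_U\Pi\sim\Pi+\delta_0,\qquad\E[U|\Pi]=0,\qquad\E|U|^2\le C .
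\]
Let $\kappa$ be the conditional law of $U$ given $\Pi$. As for the extra head schemes of \cite{HP}, stationarity and the Mecke formula give, for $F\ge0$,
\[
\E\iint F(\tau_y\Pi,y)\,\pi_x(dy)\,dx=\int\E F(\tau_U\Pi,y)\,dy=\E\int F(\tau_y\Pi,y)\,\Pi(dy).
\]
Thus $\int\pi_x\,dx=\Pi$ almost surely, and $\pi\in\MT(\lambda,\Pi)$. Exchanging the roles of the uniform point and the sample point gives an element of $\MT(\Pi,\lambda)$. Composition gives one of $\MT(\Pi,\Pi')$.

\smallskip
``(2) $\Rightarrow$ (1)'': For $\pi\in\MT(\xi,\eta)$, define the stationary matrix-valued measure
\[
a=\iint\int_0^1(1-s)\,(y-x)\otimes(y-x)\,\delta_{x+s(y-x)}\,ds\,\pi_x(dy)\,\xi(dx).
\]
Its total variation has intensity at most $V(\pi)/2$. By Taylor's formula and the martingale property, $f*(\eta-\xi)=\sum_{i,j}\partial_{ij}f*a_{ij}$ for $f\in C_c^\infty$.

Fix a nonzero even $f\ge0$ in $C_c^\infty$, and put $f_J=\sum_{j=0}^J2^{j(2-d)}f(2^{-j}\cdot)$. The kernels $\nabla^2f_J$ satisfy the Calder\'on--Zygmund conditions uniformly in $J$. They therefore satisfy a uniform weak $(1,1)$ inequality \cite[Chapter II]{St}. Apply it to the restriction of $a$ to a ball, take expectations, divide by the volume and let the radius grow. This yields
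\[
\PP\big(|\eta(f_J)-\xi(f_J)|>b\big)\le CV(\pi)/b\qquad\text{for all }J\text{ and all }b>0 .
\]
If $d\le4$, then $\|f_J\|_2^2\ge\|f\|_2^2\sum_{j\le J}2^{j(4-d)}\to\infty$ and $\|f_J\|_\infty=o(\|f_J\|_2)$. By the central limit theorem for Poisson integrals, $(\eta(f_J)-\xi(f_J))/\|f_J\|_2$ has a nondegenerate Gaussian limit. This contradicts the last display.\qed

\section{Preparation for the proof of the second part of Theorem \ref{thm:main}}\label{sec:prep}

From now on $d=4$. Let $W$ be white noise on $\T^4$, with Fourier coefficients $\hat W(k)$ for $k\in2\pi\Z^4$. Let $W_N$ be its projection to the frequencies $0<|k|\le e^N$. For a smooth periodic $\varphi\ge0$, a nonempty set $\cT\subseteq\cS$ and a smooth $u\in\cS$, put
\[
G_N(\cT,\varphi)=\E\sup_{u\in\cT}W_N(\varphi u),\qquad U(A)=(\det A)^{1/4},\qquad\cA_\varphi(u)=\int_{\T^4}\varphi\,U(2I+\nabla^2u).
\]
We need the constants
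\[
c_0=\frac{|S^3|}{(2\pi)^4}=\frac1{8\pi^2},\qquad c_*=4\sqrt{\frac{c_0}3}=\frac1\pi\sqrt{\frac23}.
\]

\begin{proposition}\label{prop:upper}
If $\varphi>0$, then
\[
\limsup_{N\to\infty}N^{-1/2}G_N(\cT,\varphi)\le c_*\limsup_{t\downarrow0}\,\sup_{u\in\cT}\cA_\varphi(u_t).
\]
\end{proposition}

\begin{proposition}\label{prop:lower}
Let $u^0\in\cS$ be smooth. Suppose that $\cT$ contains every $u\in\cS$ for which $\|\nabla u-\nabla u^0\|_\infty$ is small enough. Then $\liminf_{N\to\infty} N^{-1/2}G_N(\cT,\varphi)\ge c_*\cA_\varphi(u^0)$.
\end{proposition}

\begin{proposition}\label{prop:transfer}
Let $\Pi_n$ be a Poisson process on $\T^4$ of intensity $n\varphi^2$, and let $P_n=n^{-1/2}(\Pi_n-n\varphi^2\lambda)$. There are $N^\pm\sim\frac14\log n$ such that
\[
(1-o(1))\,G_{N^-}(\cT,\varphi)-C\log\log n\le\E\sup_{u\in\cT}P_n(u)\le G_{N^+}(\cT,\varphi)+C\log\log n .
\]
The same holds for $-P_n$. It holds for the difference of two independent copies of $P_n$, with $\sqrt2\,G$ in place of $G$.
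\end{proposition}

The proof of Proposition \ref{prop:transfer} is in Appendix \ref{app:transfer}. The other two proofs rest on two identities for a positive definite matrix $A$. For symmetric $H$, let $H^A$ be the trace-free part of $A^{-1/2}HA^{-1/2}$. Direct computation gives
\begin{equation}\label{eq:hess}
-D^2U(A)[H,H]=\tfrac14U(A)\,|H^A|^2,\qquad|(k\otimes k)^A|^2=\tfrac34\langle A^{-1}k,k\rangle^2 .
\end{equation}
Computing the volume of the ellipsoid $\{\langle A^{-1}k,k\rangle\le1\}$ in polar coordinates gives
\begin{equation}\label{eq:sphere}
\frac1{|S^3|}\int_{S^3}\langle A^{-1}e,e\rangle^{-2}\,de=U(A)^2 .
\end{equation}

\section{The upper bound}\label{sec:upper}

\subsection{Outline and objectives}

We decompose $W_N(\varphi u)$ along the heat flow of $u$. At each scale we freeze the Hessian on a region much larger than the wavelength of the noise. Lemma \ref{lem:gauge} lets us adapt the representation of the noise to the frozen Hessian. Where that Hessian is bounded, the gain is controlled with the sharp constant by the increase of $\int\varphi\,U$ along the heat flow. Where it is large, it is mostly close to rank one. Its direction then barely moves at finer scales, and this makes the gain small.

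Fix $\Lambda>1$ and put $Z=\int_{1/\Lambda}^\Lambda e^{-r}dr$. Constants $C$ may depend on $\Lambda$ and $\varphi$. All estimates are uniform in $u\in\cS$. Set
\[
\delta=(\log N)^{-3},\qquad R=N^{100},\qquad\mathcal I=[e^{-2N}/\Lambda,\,R^{-4}],\qquad s=R^2t,\qquad t'=t+s .
\]
The letter $P$ denotes quantities bounded by $C(\log N)^C$. For large $N$ we have $\int_{\mathcal I}dt/t\le2N$.

For $u\in\cS$ put
\[
A_t=(2+\delta)I+\nabla^2u_t\ge\delta I,\qquad\rho_t=\tr A_t,\qquad\theta_t=A_t/\rho_t .
\]
Then $\rho_t=\rho_0*\gamma^t$, where $\rho_0$ is a positive measure of mass $4(2+\delta)$. The function $\psi=u+(1+\delta/2)|x|^2$ is convex. Hence $r\mapsto\int\psi(x+rz)\,\gamma(dz)$ is convex, and its derivative is $r\rho_{r^2}(x)$. It follows that
\begin{equation}\label{eq:frost}
\rho_t\le R\rho_s .
\end{equation}
Let $\QQ_t(dx,dy)=\rho_t(x)\,\gamma_y^s(dx)\,dy$, where $x\in\R^4$ and $y\in[0,1)^4$. Up to normalization and a common integer shift, $\QQ_t$ is the law of $(X_t,X_{t'})$ for a Brownian motion $X$ started from $\rho_0$.

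Let $K_t=\{k:1/\Lambda\le t|k|^2\le\Lambda\}$ and $\hat k=k/|k|$. A \emph{multiplier} is a scalar or tensor-valued function $m$ on $K_t$ with $m(-k)=\overline{m(k)}$. We write
\[
g_t^m(x)=t\sum_{k\in K_t}m(k)\,e^{-t|k|^2/2}\,\hat W(k)\,e^{\ii k\cdot x},\qquad\sigma_m^2=\E|g_t^m(0)|^2,\qquad g_t=g_t^1 .
\]
Since $\#K_t\le Ct^{-2}$, we have $\sigma_m\le C\sup|m|$. We call $\eps_t\ge0$ \emph{negligible} if it is a random variable that does not depend on $u$ and satisfies $\E\eps_t^2\le CN^{-10}$ uniformly in $t\in\mathcal I$. The next lemma is proved in Appendix \ref{app:noise}.

\begin{lemma}\label{lem:noise}
Let $t\in\mathcal I$, and let $\mathcal M$ be a deterministic family of at most $e^N$ multipliers, each bounded by $CN$. There is a negligible $\eps_t$ with the following properties.
\begin{enumerate}
\item[(i)] $\|g_t^m\|_{L^2(\gamma_y^s)}\le(1+C/N)\sigma_m+\eps_t$ for all $m\in\mathcal M$ and all $y$.
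\item[(ii)] $\|g_t^{m_y}(x)\|_{L^{16}(\QQ_t)}\le C\sqrt{\log N}\,\sup_y\sigma_{m_y}+\eps_t$ for all $u\in\cS$ and all Borel maps $y\mapsto m_y\in\mathcal M\cup\{0\}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:gauge}
Suppose in addition that every $b\in\mathcal M$ takes values in the real symmetric matrices and satisfies $\langle b(k),\hat k\otimes\hat k\rangle=1$. Then there is a negligible $\eps_t$ such that, for all $u\in\cS$ and all Borel maps $y\mapsto b_y\in\mathcal M$,
\[
\int_{\T^4}\Big|\int\big(g_t\rho_t-\langle g_t^{b_y},A_t\rangle\big)\,d\gamma_y^s\Big|\,dy\le\eps_t .
\]
\end{lemma}

\begin{proof}
Put $c=I-b$ and $B=c-(c\hat k)\otimes\hat k+\hat k\otimes(c\hat k)$. Then $B\hat k=0$, and the symmetric part of $B$ is $c$. So the inner integrand equals $\langle g_t^B,A_t\rangle$. The multiplier
\[
m_{ijl}=\frac{\hat k_lB_{ij}-\hat k_jB_{il}}{\ii\sqrt t\,|k|}
\]
is bounded by $CN$ and satisfies $(g_t^B)_{ij}=\sqrt t\sum_l\partial_l(g_t^m)_{ijl}$. It is antisymmetric in $(j,l)$, while $\partial_l(A_t)_{ij}$ is symmetric. After integration by parts, only the derivative of the Gaussian density remains. The quantity to be estimated is thus at most
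\[
R^{-1}\int|g_t^{m_y}(x)|\,\frac{|x-y|}{\sqrt s}\,d\QQ_t ,
\]
and Lemma \ref{lem:noise}(ii) applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}

\emph{Step 1: decomposition into scales.} Let $J_t(u)=\int g_t\,\Delta(\varphi u)_t$. In the integral $-\int_{e^{-2N}/\Lambda}^\infty J_t(u)\,dt/t$, each Fourier mode of $W_N(\varphi u)$ appears with coefficient $Z$. The other modes are independent of these and centered. By Jensen's inequality and the symmetry of $W$,
\[
Z\,G_N(\cT,\varphi)\le\E\sup_{u\in\cT}\int_{e^{-2N}/\Lambda}^\Lambda J_t(u)\,\frac{dt}t .
\]
Since $|J_t(u)|\le C\|g_t\|_\infty$, the range $t>R^{-4}$ contributes $O((\log N)^{3/2})$.

Let $t\in\mathcal I$. We have $\Delta(\varphi u)=\varphi\rho_0+h$, where $\nabla h$ has total variation at most $C$. The contribution of $h$ is at most $C\|\nabla\Delta^{-1}g_t\|_\infty$, which is negligible. Moreover $\|(\varphi\rho_0)_t-\varphi_s\rho_t\|_{L^1}\le C\sqrt s\le C/R$. Hence, up to a negligible error,
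\begin{equation}\label{eq:J}
J_t(u)=\int_{\T^4}\varphi(y)\int g_t\rho_t\,d\gamma_y^s\,dy .
\end{equation}
We split the outer integral according to the size of $\rho_{t'}(y)$.

\medskip
\emph{Step 2: the region $\rho_{t'}(y)>\delta^{-2}$.} Fix an $N^{-3}$-net, of polynomial size, of the positive semidefinite matrices of trace one. Let $\theta$ be a point of the net nearest to $\theta_{t'}(y)$. Let $\hat k'$ be the component of $\hat k$ orthogonal to a top eigenvector of $\theta$. Let $S(k)$ be the component of $\hat k\otimes\hat k$ orthogonal to $\theta$. Then
\[
|S(k)|^2=1-\frac{\langle\theta\hat k,\hat k\rangle^2}{|\theta|^2}\ge1-\frac{|\theta\hat k|^2}{|\theta|^2}\ge\frac{|\hat k'|^2}4 .
\]
We apply Lemma \ref{lem:gauge} with $b=b'+b''$, where
\[
b'=|S|^{-2}S\,\mathbf 1_{\{|\hat k'|>1/N\}},\qquad b''=I\,\mathbf 1_{\{|\hat k'|\le1/N\}} .
\]
For $r\ge1/N$, at most $Cr^3t^{-2}$ points of $K_t$ satisfy $|\hat k'|\le r$. Therefore $\sigma_{b'}\le C$ and $\sigma_{b''}\le CN^{-3/2}$. Since $b'\perp\theta$, we have $\langle g_t^{b'},A_t\rangle=\rho_t\langle g_t^{b'},\theta_t-\theta\rangle$.

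Put $\Delta_t=|\theta_t(x)-\theta_{t'}(y)|$. By Lemma \ref{lem:noise}(ii) and H\"older's inequality, this region contributes to \eqref{eq:J} at most
\begin{equation}\label{eq:large}
C\sqrt{\log N}\,\Big(\big\|\Delta_t\mathbf 1_{\{\rho_{t'}(y)>\delta^{-2}\}}\big\|_{L^{16/15}(\QQ_t)}+N^{-3/2}\Big)+\eps_t .
\end{equation}
Since $A_{t'}=A_t*\gamma^s$, the process $\theta_t(X_t)$ is a martingale as $t$ decreases. It takes values in the unit ball. Along a geometric sequence of times with ratio $1+R^2$, its squared increments therefore have expected sum at most $1$. After the first time that $|\theta_t(X_t)|^2\ge1-\delta$, they have expected sum at most $\delta$. Put $E_t=\{|\theta_{t'}(y)|^2\ge1-\delta\}$. Integrating over the starting point of the sequence gives
\[
\int_{\mathcal I}\|\Delta_t\|_{L^2(\QQ_t)}^2\frac{dt}t\le C\log N,\qquad\int_{\mathcal I}\|\Delta_t\mathbf 1_{E_t}\|_{L^2(\QQ_t)}^2\frac{dt}t\le C\delta\log N .
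\]
On the other hand, \eqref{eq:null} gives
\[
\QQ_t\big(\{\rho_{t'}(y)>\delta^{-2}\}\setminus E_t\big)\le\delta\int\big(\rho_{t'}^2-|A_{t'}|^2\big)\le C\delta .
\]
So the norm in \eqref{eq:large} is at most $C\|\Delta_t\mathbf 1_{E_t}\|_2+C\delta^{7/16}\|\Delta_t\|_2$. By the Cauchy--Schwarz inequality, the integral of \eqref{eq:large} against $dt/t$ is at most $C\delta^{7/16}\sqrt N\log N=o(\sqrt N)$, apart from the negligible terms.

\medskip
\emph{Step 3: the region $\rho_{t'}(y)\le\delta^{-2}$.} Fix an $N^{-3}$-net, of polynomial size, of $\{A\ge\delta I,\ \tr A\le\delta^{-2}\}$. Let $A$ be a point of the net nearest to $A_{t'}(y)$. Put
\[
\beta=\frac{(\hat k\otimes\hat k)^A}{|(\hat k\otimes\hat k)^A|^2},\qquad b=A^{-1/2}\beta A^{-1/2},\qquad m_l=\frac{\hat k_l\,\beta}{\ii\sqrt t\,|k|},\qquad m=(m_l)_{l\le4} .
\]
Then $\langle b,H\rangle=\langle\beta,H^A\rangle$, so Lemma \ref{lem:gauge} applies to $b$. Moreover $g_t^\beta=\sqrt t\sum_l\partial_lg_t^{m_l}$. We integrate by parts. The derivative of the Gaussian density gives a negligible term, as in Lemma \ref{lem:gauge}. Up to negligible errors, this region thus contributes at most
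\begin{equation}\label{eq:bounded}
\int_{\{\rho_{t'}\le\delta^{-2}\}}\varphi(y)\int|g_t^m|\,\sqrt t\,|\nabla A_t|_A\,d\gamma_y^s\,dy,\qquad\text{where }|\nabla A_t|_A^2:=\sum_l|(\partial_lA_t)^A|^2 .
\end{equation}
By \eqref{eq:hess}, $|\beta|^2=\frac43\langle A^{-1}\hat k,\hat k\rangle^{-2}$. The sum defining $\sigma_m^2$ is a Riemann sum of relative mesh $O(\sqrt t)=O(R^{-2})$. Hence \eqref{eq:sphere} gives, uniformly in $A$ and $t$,
\begin{equation}\label{eq:sigma}
\sigma_m^2\sim\tfrac43\,U(A)^2c_0\int_{\{1/\Lambda\le tr^2\le\Lambda\}}t\,r\,e^{-tr^2}\,dr=\tfrac23\,c_0Z\,U(A)^2 .
\end{equation}

\medskip
\emph{Step 4: large oscillations.} Let $M_t$ be the set of $(x,y)$ with $\rho_{t'}(y)\le\delta^{-2}$ and $|A_t(x)-A_{t'}(y)|>N^{-1/100}$. Differentiating the heat kernel shows that $\sqrt t\,|\nabla A_t(x)|/\rho_t(x)$ is at most the conditional mean of $|X_t-X_0|/\sqrt t$ given $X_t=x$ modulo $\Z^4$. It is therefore bounded in $L^{16}(\QQ_t)$. By Lemma \ref{lem:noise}(ii), the part of \eqref{eq:bounded} over $M_t$ is at most $P(1+\eps_t)\,\QQ_t(M_t)^{7/8}$.

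Let $\Phi(B)=\sqrt{1+|B|^2}$. For $|B|\le\delta^{-2}$ and all $B'$,
\[
\min(|B'-B|^2,|B'-B|)\le P\big[\Phi(B')-\Phi(B)-\langle D\Phi(B),B'-B\rangle\big].
\]
Take $B'=A_t(x)$ and $B=A_{t'}(y)$. On $M_t$, $\rho_t(x)$ is at most $PN^{1/50}$ times the left side. The linear term has integral zero under $\gamma_y^s(dx)$. Hence
\[
\QQ_t(M_t)\le PN^{1/50}\Big(\int\Phi(A_t)-\int\Phi(A_{t'})\Big).
\]
The function $t\mapsto\int\Phi(A_t)$ is bounded and nonincreasing, so $\int_{\mathcal I}\QQ_t(M_t)\,dt/t\le PN^{1/50}$. By H\"older's inequality, the sets $M_t$ contribute in total at most $PN^{1/8+1/50}=o(\sqrt N)$, apart from negligible terms.

\medskip
\emph{Step 5: the main term.} We first claim that $|\nabla A_t|\le P|\nabla A_t|_A$. Write $\partial_lA_t=c_lA+H_l$ with $|H_l|\le P|\nabla A_t|_A$. The identity $\operatorname{div}A_t=\nabla\tr A_t$ gives $|((\tr A)I-A)c|\le P|\nabla A_t|_A$. Since $(\tr A)I-A\ge3\delta I$, the claim follows.

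Outside $M_t$ we have $|A_t(x)-A|\le2N^{-1/100}$. The claim then implies
\[
|\nabla A_t|_A^2\le(8+o(1))\frac{D_t}{U(A)},\qquad\text{where }D_t:=\tfrac18U(A_t)\,|\nabla A_t|_{A_t}^2 .
\]
By \eqref{eq:hess}, $D_t=(\partial_t-\frac12\Delta)U(A_t)$. Put $F(t)=\int\varphi\,U(A_t)+Ct$. Since $\int U(A_t)\le2+\delta$, we can choose $C$ so that $F'\ge\int\varphi D_t\ge0$.

Now apply the Cauchy--Schwarz inequality in $x$, using Lemma \ref{lem:noise}(i) and \eqref{eq:sigma}. Then apply it in $y$, using $\varphi_s\le(1+o(1))\varphi$. Since $\frac23c_0\cdot8=c_*^2$, the part of \eqref{eq:bounded} outside $M_t$ is at most
\[
\big(c_*\sqrt Z+o(1)+P\eps_t\big)\sqrt{F(t')\,tF'(t)} .
\]
The function $F$ is nondecreasing and bounded on $(0,1]$. So $\int_{\mathcal I}(F(t')-F(t))\,dt/t\le C\log N$, and
\begin{align*}
\int_{\mathcal I}\sqrt{F(t')\,tF'(t)}\,\frac{dt}t&\le\Big(2N\int_{\mathcal I}FF'\,dt\Big)^{1/2}+\Big(C\log N\int_{\mathcal I}F'\,dt\Big)^{1/2}\\
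&\le\sqrt N\,F(R^{-4})+C\sqrt{\log N}.
\end{align*}
The term with $\eps_t$ contributes at most $P(\int_{\mathcal I}\eps_t^2\,dt/t)^{1/2}$, whose mean tends to zero.

For $B\ge0$ we have $U(B+\delta I)\le U(B)+C\delta^{1/4}(1+\tr B)^{3/4}$. Hence $F(R^{-4})\le\cA_\varphi(u_{R^{-4}})+o(1)$. Collecting Steps 1--5 gives
\[
Z\,G_N(\cT,\varphi)\le c_*\sqrt{ZN}\,\sup_{u\in\cT}\cA_\varphi(u_{R^{-4}})+o(\sqrt N).
\]
Let $N\to\infty$ and then $\Lambda\to\infty$, so that $Z\to1$.\qed

\section{The lower bound}\label{sec:lower}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Fix a small $\alpha>0$ and a large $K$. Constants may depend on both unless we say otherwise. Put $L=N^{1/100}$ and $J=\lfloor(1-\alpha)N/L\rfloor$. For $1\le j\le J$ set
\[
h_j=\frac1{\lceil e^{jL}\rceil},\qquad\Xi_j=\big\{k:\ e^{jL+\sqrt L}<|k|\le e^{(j+1)L-\sqrt L}\big\},\qquad\eps_j=\frac4{\sqrt{3c_0(N-jL)}} .
\]
Let $W^j$ be the projection of $W$ to $\Xi_j$. These fields are independent.

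\emph{Step 1: construction.} We build smooth convex functions $\psi_j$, depending on $W^1,\dots,W^j$, starting from $\psi_0=u^0+|x|^2$. Given $\psi_{j-1}$, divide $\T^4$ into cubes $Q$ of side $h_j$. Let $A$ be the value of $\nabla^2\psi_{j-1}$ at the center of $Q$. Call $Q$ \emph{active} if $A\ge K^{-7}I$ and $\tr A\le K$. For active $Q$ put
\[
w_Q(x)=\frac{\eps_j}{U(A)}\sum_{k\in\Xi_j}\frac{\hat W(k)\,e^{\ii k\cdot x}}{\langle A^{-1}k,k\rangle^2}.
\]
Let $E_Q$ be the event that, everywhere on $Q$,
\[
|\nabla^2w_Q|\le L^2N^{-1/2},\qquad h_j^{-2}|w_Q|+h_j^{-1}|\nabla w_Q|+h_{j+1}|\nabla^3w_Q|\le e^{-\sqrt L}.
\]
Write $\PP_j$ and $\E_j$ for conditioning on $W^1,\dots,W^{j-1}$. The standard deviation of $\nabla^2w_Q$ is $O(\sqrt{L/N})$. Those of the other three fields are $O(N^{-1/2}e^{-\sqrt L})$. The side of $Q$ is at most $e^L$ wavelengths, so $\PP_j(E_Q^c)\le e^{-cL^3}$.

Choose a smooth cutoff $0\le\chi_Q\le1$ supported in $Q$. We require that $\chi_Q=1$ outside a fraction $O(1/N)$ of $Q$, and that $|\nabla^i\chi_Q|\le C(N/h_j)^i$ for $i\le3$. Set
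\[
f_Q=\mathbf 1_{E_Q}\chi_Qw_Q,\qquad\psi_j=\psi_{j-1}+\sum_{Q\text{ active}}f_Q,
\]
with the sum extended periodically. Let $\iota=CN^4e^{-\sqrt L}$, which is smaller than any power of $1/N$. The definition of $E_Q$ gives
\[
|\nabla^2f_Q-\mathbf 1_{E_Q}\chi_Q\nabla^2w_Q|\le\iota,\qquad h_{j+1}\|\nabla^3\psi_j\|_\infty\le\iota,\qquad\|\nabla\psi_j-\nabla\psi_0\|_\infty\le\iota .
\]
In particular $\nabla^2\psi_{j-1}=A+O(\iota)$ on $Q$. On active cubes the Hessian changes by $O(L^2N^{-1/2})$, so $\psi_j$ is convex for large $N$. After we subtract its mean, $\psi_J-|x|^2$ lies in $\cT$. This mean and $u^0$ contribute $O(1)$, so
\begin{equation}\label{eq:gain}
G_N(\cT,\varphi)\ge\sum_{j\le J}\E\sum_{Q\text{ active}}W_N(\varphi f_Q)-C .
\end{equation}

\emph{Step 2: the loss in the determinant.} By \eqref{eq:sphere}, $\sum_{k\in\Xi_j}\langle A^{-1}k,k\rangle^{-2}\sim c_0L\,U(A)^2$, uniformly over active cubes. Together with \eqref{eq:hess}, this gives at every point
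\begin{align}
\E_j[w_QW^j]&\sim\eps_jc_0L\,U(A),\label{eq:cov}\\
-\E_jD^2U(A)[\nabla^2w_Q,\nabla^2w_Q]&\sim\tfrac3{16}\eps_j^2c_0L\,U(A)=\frac L{N-jL}\,U(A).\notag
\end{align}
Expand $U(\nabla^2\psi_j)$ around $\nabla^2\psi_{j-1}$. The linear term has conditional mean zero, because $f_Q$ is odd in $W^j$. The cubic remainder is $O(L^6N^{-3/2})=o(L/N)$. Thus $a_j:=\E\int\varphi\,U(\nabla^2\psi_j)$ satisfies
\[
a_j\ge a_{j-1}\Big(1-\frac{(1+o(1))L}{2(N-jL)}\Big).
\]
Consequently $a_j\ge(\cA_\varphi(u^0)-o(1))\sqrt{1-jL/N}$, uniformly in $j\le J$.

\emph{Step 3: the gain.} On an inactive cube, $\nabla^2\psi_{j-1}$ has trace above $K/2$ or an eigenvalue below $2K^{-7}$. The set where the trace exceeds $K/2$ has measure at most $16/K$. By \eqref{eq:null} and H\"older's inequality, the integral of $U$ over that set is at most $16K^{-3/4}$. On the rest of the inactive cubes, $U\le K^{-1}$. So inactive cubes contribute at most $C'K^{-3/4}$ to $a_{j-1}$, where $C'$ depends only on $\varphi$.

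The function $f_Q$ is odd in $W^j$ and independent of all frequencies outside $\Xi_1,\dots,\Xi_j$. We may therefore replace $W_N$ by $W^j$ in the $j$th term of \eqref{eq:gain}. Removing $\mathbf 1_{E_Q}$ costs at most $Ce^{2L}\PP_j(E_Q^c)^{1/2}$ per unit volume, which is smaller than any power of $1/N$. By \eqref{eq:cov},
\begin{align*}
G_N(\cT,\varphi)&\ge\sum_{j\le J}\eps_jc_0L\,\big(a_{j-1}-C'K^{-3/4}\big)-o(\sqrt N)\\
&\ge\big((1-\alpha)\,c_*\cA_\varphi(u^0)-2c_*C'K^{-3/4}-o(1)\big)\sqrt N .
\end{align*}
Let $N\to\infty$, then $K\to\infty$ and $\alpha\downarrow0$.
\end{proof}

\section{Proofs of the second part of Theorem \ref{thm:main} and of Theorem \ref{thm:euclid}}\label{sec:end}

We begin with reductions common to both theorems. Changing one sample point changes the dual value by $O(1/n)$. By the Efron--Stein inequality its variance is $O(1/n)$, so it suffices to treat expectations.

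Next we replace $n$ by an independent Poisson number of points with mean $n$. Apply \eqref{eq:entropy} to the points added or removed. This shows that $\E\sup_\cT\pm\sqrt n\,(\mu_n-\mu)(u)$ differs by $O(1)$ from $\E\sup_\cT\pm P_n(u)$, where $P_n$ is formed with intensity $np$.

The latter expectation increases with the intensity, by superposition and Jensen's inequality. Since $p$ is regular, there are smooth functions with $0\le\varphi_-\le\sqrt p\le\varphi_+$ and $\varphi_+>0$ that are arbitrarily close to $\sqrt p$ in $L^{4/3}$. By \eqref{eq:null},
\[
|\cA_{\varphi_\pm}(u)-\cA_{\sqrt p}(u)|\le2\|\varphi_\pm-\sqrt p\|_{4/3}.
\]
By Propositions \ref{prop:upper}--\ref{prop:transfer}, all limit points of $\sqrt{n/\log n}\;\E\sup_\cT\pm(\mu_n-\mu)(u)$ therefore lie between
\begin{equation}\label{eq:sandwich}
\frac{c_*}2\,\cA_{\sqrt p}(u^0)\qquad\text{and}\qquad\frac{c_*}2\,\limsup_{t\downarrow0}\,\sup_{u\in\cT}\cA_{\sqrt p}(u_t),
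\end{equation}
for every $u^0$ as in Proposition \ref{prop:lower}. For two independent samples, both bounds are multiplied by $\sqrt2$. Put $m(p)=(\int p^{2/3})^{3/4}$, and let $\tilde p$ be the probability density proportional to $p^{2/3}$.

\begin{proof}[Proof of \eqref{eq:main}]
By Lemma \ref{lem:dual} we take $\cT=\cS$. H\"older's inequality and \eqref{eq:null} give $\cA_{\sqrt p}\le2m(p)$. By the periodic Brenier theorem \cite{CE}, there is $u\in\cS$ such that $x+\frac12\nabla u$ maps $\tilde p$ to $\lambda$. Its Alexandrov Hessian satisfies $\det(2I+\nabla^2u)=16\tilde p$ a.e.\ on $\{p>0\}$, see \cite{Mc}. As $t\downarrow0$, $\nabla^2u_t$ converges a.e.\ to this Hessian. Fatou's lemma gives $\liminf_{t\downarrow0}\cA_{\sqrt p}(u_t)\ge2m(p)$. Taking $u^0=u_t$ in \eqref{eq:sandwich}, we find that the limit is $c_*m(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
Both sides scale in the same way, so we may assume that $p$ is supported in the ball $B_{1/5}$. We regard $\mu$ as a measure on $\T^4$. Let $\cT$ consist of all $u\in\cS$ for which $u+|x|^2$ is $\frac1{10}$-Lipschitz on $B_{1/4}$.

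Let $\psi$ be convex and $\frac1{10}$-Lipschitz on $\R^4$, with $\psi(0)=0$. The function $\max(\psi,|x|^2-\frac1{10})$ equals $\psi$ near the closure of $B_{1/4}$, and it equals $|x|^2-\frac1{10}$ outside $B_{2/5}$. Subtracting $|x|^2$ and a constant, and extending periodically, gives an element of $\cT$. Conversely, for $u\in\cT$, the restriction of $u+|x|^2$ to $B_{1/4}$ extends to a convex $\frac1{10}$-Lipschitz function on $\R^4$. By \eqref{eq:bary},
\[
\E\mathcal B(\mu,\mu_n)=10\,\E\sup_{u\in\cT}(\mu-\mu_n)(u)+O(n^{-1/2}).
\]

For $u\in\cT$, the gradient of $u_t+|x|^2$ maps $B_{1/5}$ into a ball of radius $\frac1{10}+o(1)$, uniformly in $u$. The unit ball has volume $\pi^2/2$. So H\"older's inequality gives
\[
\cA_{\sqrt p}(u_t)\le\tfrac1{10}(\pi^2/2)^{1/4}m(p)+o(1).
\]
For the opposite bound, take a $b$-Lipschitz Brenier potential from $\tilde p$ to the uniform law on $B_b$, where $b<\frac1{10}$. Let $u$ be the associated element of $\cT$. For small $t$, the function $u^0=u_t$ is admissible in Proposition \ref{prop:lower}. As above, $\liminf_{t\downarrow0}\cA_{\sqrt p}(u_t)\ge b(\pi^2/2)^{1/4}m(p)$. Let $b\uparrow\frac1{10}$. By \eqref{eq:sandwich}, the limit is
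\[
\frac{c_*}2\Big(\frac{\pi^2}2\Big)^{1/4}m(p)=(72\pi^2)^{-1/4}m(p).
\]
The proof for $\mathcal B(\mu_n,\mu)$ is identical.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:noise}}\label{app:noise}

Regard $g_t^m$ as a linear function of $W\in L^2(\T^4)$. Its operator norm is at most $CNt$ into $L^2(\T^4)$ and at most $CN$ into $L^\infty$. For $s'\in[s/2,2s]$, the periodization of $\gamma_y^{s'}$ has density at most $Cs^{-2}$. Hence the operator norm into $L^q(\gamma_y^{s'})$ is at most $CNR^{-4/q}$ for $q\in\{2,16\}$.

Put $\Psi_m=(|g_t^m|-C_1\sigma_m\sqrt{\log N})_+$, with $C_1$ large. The random variables $\|g_t^m\|_{L^2(\gamma_y^{s'})}$ and $\|\Psi_m\|_{L^{16}(\gamma_y^{s'})}$ have means at most $\sigma_m$ and $R^{-1}$, respectively. They are Lipschitz functions of $W$, with the constants just found.

Let $y$ range over a grid of mesh $\sqrt s/N$. There are at most $e^{CN}$ pairs $(m,y)$. By Gaussian concentration, the largest excess over the mean has $L^2(\PP)$ norm at most $CN^{3/2}R^{-4/q}$. We pass from the grid to all $y$ by the inequality
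\[
\gamma_y^{s'}\le(1+C/N)\,\gamma_{y'}^{(1+1/N)s'},\qquad|y-y'|\le\sqrt s/N,\quad s'\in\{s/2,s\}.
\]
This proves (i). It also shows that $\Gamma:=\sup_{m,y}\|\Psi_m\|_{L^{16}(\gamma_y^{s/2})}$ has $L^2(\PP)$ norm at most $CN^{3/2}R^{-1/4}$.

For (ii), we use \eqref{eq:frost} and the identity
\[
\gamma^s(x-z)\,\gamma^s(x-y)=\gamma^{2s}(y-z)\,\gamma^{s/2}\big(x-\tfrac{y+z}2\big).
\]
They give
\[
\int\Psi_{m_y}^{16}\,d\QQ_t\le R\int_{[0,1)^4}\int_{\R^4}\gamma^{2s}(y-z)\int\Psi_{m_y}^{16}\,d\gamma^{s/2}_{(y+z)/2}\,\rho_0(dz)\,dy\le CR\,\Gamma^{16}.
\]
Since $R^{1/16}\Gamma$ is negligible, (ii) follows.\qed

\section{Proof of Proposition \ref{prop:transfer}}\label{app:transfer}

Let $r=n^{-1/4}(\log n)^{10}$. Let $\vartheta$ be a smooth even probability density supported in the unit ball, and put $\vartheta_r=r^{-4}\vartheta(\cdot/r)$.

\medskip
\emph{Step 1: small scales.} We show that
\begin{equation}\label{eq:small}
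\E\sup_{u\in\cS}|P_n(u-u*\vartheta_r)|\le C\log\log n .
\end{equation}
Divide $\T^4$ into cubes $Q$ of side $\ell\asymp r\log n$. For $\psi=u+|x|^2$, put $a_Q=\ell^{-4}\Delta\psi(CQ)$, where $CQ$ is a concentric dilate of $Q$. Then $\sum_Qa_Q\le C\ell^{-4}$.

After subtracting its tangent plane at the center of $Q$, the function $\psi$ is $C\ell a_Q$-Lipschitz on $3Q$. To see this, note that it is then nonnegative, and that its spherical mean $M(\varrho)$ is convex with $M(0)=0$. So $M(\varrho)\le\varrho M'(\varrho)=c\varrho^{-2}\Delta\psi(B_\varrho)$. By subharmonicity and convexity, this bounds $\psi$ and its gradient on smaller balls.

Let $Z_Q$ be the supremum of $|P_n(\mathbf 1_Q(f-f*\vartheta_r))|$ over convex $\ell$-Lipschitz functions $f$ on $3Q$. Then
\[
|P_n(u-u*\vartheta_r)|\le C\ell^{-4}\max_QZ_Q+Cr^2|P_n(1)| .
\]
The functions $f-f*\vartheta_r$ are bounded by $\ell r$ on $Q$, and their $\eps$-entropy is $O((\ell^2/\eps)^2)$. Condition on the number $m_Q$ of points in $Q$. We have $\sqrt n\,Z_Q\le S_Q+\ell r|m_Q-\E m_Q|$, where $S_Q$ is the supremum of a centered sum of $m_Q$ i.i.d.\ terms. By \eqref{eq:entropy}, $S_Q$ has conditional mean at most $C\ell^2\sqrt{m_Q}\log(2+m_Q)$. By the bounded differences inequality, it has sub-Gaussian deviations of size $C\ell r\sqrt{m_Q}$.

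There are at most $n$ cubes, and $\E m_Q\le Cn\ell^4\asymp(\log n)^{44}$. Hence
\[
\E\max_QZ_Q\le C\big(\ell^4\log\log n+\ell^3r\sqrt{\log n}\big),
\]
which proves \eqref{eq:small}.

\medskip
\emph{Step 2: coupling.} Now divide $\T^4$ into cubes $Q$ of side $h\asymp n^{-1/4}(\log n)^5$. Independently in each cube, couple $\Pi_n(Q)$ and $W(\varphi\mathbf 1_Q)$ by their quantiles, and then complete the two processes. Under the quantile coupling, a Poisson variable differs from the Gaussian with the same mean and variance by an amount with uniformly exponential tails \cite{KMT}. Together with Bernstein's inequality, this gives, for smooth $F$ and $q\ge2$,
\[
\|P_n(F\mathbf 1_Q)-W(\varphi F\mathbf 1_Q)\|_{L^q}\le Cq\big(n^{-1/2}\sup_Q|F|+h^3\sup_Q|\nabla F|\big).
\]
These variables are centered and independent. The Marcinkiewicz--Zygmund inequality yields
\begin{equation}\label{eq:couple}
\|P_n(F)-W(\varphi F)\|_{L^q}\le Cq^{3/2}\Big(\sum_Q\big(n^{-1}\sup_Q|F|^2+h^6\sup_Q|\nabla F|^2\big)\Big)^{1/2}.
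\end{equation}

Let $\mathcal G_x$ be the Green function of the Laplacian on $\T^4$ with pole $x$, and put $F_x=\mathcal G_x*\vartheta_r$. Then
\[
P_n(u*\vartheta_r)-W((\varphi u)*\vartheta_r)=\int D(x)\,\Delta u(dx),\qquad D(x):=P_n(F_x)-W((\varphi\mathcal G_x)*\vartheta_r).
\]
We have $|\nabla^jF_x(z)|\le C(r+|z-x|)^{-2-j}$ for $j\le2$. So, for $F=F_x$ and for $F=r\nabla_xF_x$, the sum in \eqref{eq:couple} is at most
\[
C\Big(\frac{\log n}{nh^4}+\frac{h^2}{r^2}\Big)\le C(\log n)^{-10}.
\]
The commutator $\varphi F_x-(\varphi\mathcal G_x)*\vartheta_r$ has $L^2$ norm $O(r\sqrt{\log n})$, and so does $r$ times its gradient in $x$. Thus
\[
\|D(x)\|_{L^q}+r\|\nabla D(x)\|_{L^q}\le Cq^{3/2}(\log n)^{-5}.
\]
Take $q=\log n$ and apply the embedding $W^{1,q}\subset L^\infty$ on cubes of side $r$. Since $r^{-4/q}\le C$, we obtain $\E\|D\|_\infty\to0$. The measures $\Delta u$ have bounded total variation. With \eqref{eq:small}, we conclude that
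\[
\E\sup_{u\in\cS}\big|P_n(u)-W((\varphi u)*\vartheta_r)\big|\le C\log\log n .
\]

\medskip
\emph{Step 3: sharp cutoff.} Convolution with $\vartheta_r$ multiplies $\hat W(k)$ by the real number $\hat\vartheta(rk)$. Define $N^\pm$ by $e^{N^\pm}=r^{-1}(\log n)^{\pm1}$. The zero mode contributes $O(1)$. Since $\Delta(\varphi u)$ has bounded total variation, the modes $|k|>e^{N^+}$ contribute at most
\[
C\,\E\Big\|\sum_{|k|>e^{N^+}}|k|^{-2}\hat\vartheta(rk)\hat W(k)e^{\ii k\cdot x}\Big\|_\infty .
\]
This is $o(1)$, by summation over dyadic shells and the rapid decay of $\hat\vartheta$.

The expected supremum over $\cT$ is a convex and even function of the coefficient of each pair $\pm k$. It is therefore nondecreasing in the modulus of that coefficient. We have $|\hat\vartheta|\le1$, and $\hat\vartheta(rk)\ge1-o(1)$ for $|k|\le e^{N^-}$. This gives both inequalities of the proposition. The remaining assertions follow from the same coupling, because $-W\sim W$ and $W-W'\sim\sqrt2\,W$ for an independent copy $W'$.\qed

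\end{document}
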